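\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{table}{section}
\numberwithin{equation}{section}

\newcommand{\bG}{\mathbf{G}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PSp}{\mathrm{PSp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\tr}{\mathrm{tr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\begin{document}

\title{Factorizations of infinite simple linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
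Finite simple groups have very few factorizations. We show that the opposite holds for simple linear groups that are not locally finite: each of them is a product of two free subgroups. More generally, let $\Gamma$ be a Zariski dense subgroup of an adjoint simple algebraic group, in any characteristic, and suppose that $\Gamma$ is not locally finite. Every subgroup $K$ of $\Gamma$ with the same two properties and the same cardinality is a factor, $\Gamma=HK$ with $H$ free and core-free. We also prove that $\Gamma$ has a faithful highly transitive action if and only if it satisfies no mixed identity, and we list the obstructions. In particular, $\PSL_n(\bbZ)$ is highly transitive for all $n\geqslant2$.
\end{abstract}

\maketitle

\section{Introduction}

A group $\Gamma$ has a \emph{factorization} with \emph{factors} $H$ and $K$ if these are subgroups with $\Gamma=HK$. Equivalently, $K$ is transitive on the coset space $\Gamma/H$. Wielandt's problem of finding the factorizations of the finite almost simple groups is now solved. The exceptional groups were treated by Hering, Liebeck and Saxl~\cite{HLS}, and the maximal factorizations by Liebeck, Praeger and Saxl~\cite{LPS}. Li, Wang and Xia~\cite{LWX} treated the linear groups with nonsolvable factors, and the classification was finished in~\cite{GLWX}.

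The outcome is that factorizations are scarce. The group $E_8(q)$ is not a product of two proper subgroups, and in each infinite family in~\cite{LWX} one factor stabilizes a $1$-space, a hyperplane or an antiflag. Factorizations of simple algebraic groups by closed subgroups are just as rare~\cite{LSS}. This paper is about arbitrary subgroups of linear groups over infinite fields.

\begin{problem}\label{Prob}
Which subgroups of an infinite simple linear group are factors, and how transitive can one factor be on the cosets of the other?
\end{problem}

The second question has a history of its own. A group is \emph{highly transitive} if it has a faithful action on an infinite set that is $l$-transitive for every $l$. Margulis and Soifer~\cite{MS} showed that finitely generated linear groups that are not virtually solvable have maximal subgroups of infinite index, and Gelander and Glasner~\cite{GG} determined which finitely generated linear groups are primitive. High transitivity is known for free groups~\cite{McD}, surface groups~\cite{Kit}, acylindrically hyperbolic groups with trivial finite radical~\cite{HO}, many groups acting on trees~\cite{FLMS}, and centre-free countable non-elementary subgroups of $\SL_2$ over a local field~\cite{GGS}. These are all results of rank one. To our knowledge it has been open whether $\PSL_n(\bbZ)$, $n\geqslant3$, is highly transitive, or even $2$-transitive on an infinite set; see~\cite{GGS,GM,HO}.

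Throughout, $\bG$ is a simple algebraic group of adjoint type over an algebraically closed field of characteristic $p\geqslant0$, and \emph{dense} means Zariski dense. A dense subgroup can be locally finite only if $p>0$. Our first result says that, apart from a cardinality condition, density is enough to make a subgroup a factor.

\begin{theorem}\label{ThmFactor}
Let $K\leqslant\Gamma$ be dense subgroups of $\bG$ such that $|K|=|\Gamma|$ and $K$ is not locally finite. Then $\Gamma=HK$ for some free subgroup $H$ that is core-free in $\Gamma$.
\end{theorem}

\begin{corollary}\label{CorFree}
A dense subgroup of $\bG$ that is not locally finite is a product of two free subgroups. So is every simple linear group that is not locally finite.
\end{corollary}

This applies to $\PSL_n(\bbZ)$, $\PSL_n(\mathbb{F}_p(t))$, $E_8(\mathbb{Q})$ and $\mathrm{SO}_3(\mathbb{R})$, for instance.

A \emph{mixed identity} of $\Gamma$ is a nontrivial element $w$ of the free product $\Gamma*\langle t\rangle$, where $\langle t\rangle\cong\bbZ$, such that $w(g)=1$ for all $g\in\Gamma$. Our second result decides exactly when $\Gamma$ is highly transitive.

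\begin{theorem}\label{ThmHigh}
Let $\Gamma$ be a dense subgroup of $\bG$ that is not locally finite. Then the following are equivalent:
\begin{enumerate}[{\rm(a)}]
\item $\Gamma$ is highly transitive;
\item $\Gamma$ has a faithful highly transitive action whose point stabilizers are free;
\item $\Gamma$ has no mixed identity;
\item $\Gamma$ contains no pair $(x,y)$ of nontrivial elements as in Table~$\ref{Tab}$.
\end{enumerate}
\end{theorem}

\begin{table}[htbp]
\caption{The obstructions $(x,y)$ to high transitivity}\label{Tab}
\begin{tabular}{|l|l|l|l|}
\hline
Row & $\bG$ & $x$ & $y$\\
\hline
1 & $B_n$, $n\geqslant3$, $p\neq2$ & negative of a reflection & $(y-1)^2=0$\\
2 & $C_n$, $n\geqslant2$ & $(xv,v)=0$ for all $v$ & long root element\\
3 & $F_4$, $p\neq2$ & involution with centralizer $B_4$ & long root element\\
4 & $F_4$, $p=2$ & short root element & long root element\\
5 & $G_2$, $p\neq3$ & order $3$ with centralizer $\SL_3$ & long root element\\
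6 & $G_2$, $p=3$ & short root element & long root element\\
\hline
\end{tabular}
\end{table}

For the groups $\PSL_n(\bbZ)$ the two theorems hold simultaneously.

\begin{corollary}\label{CorZ}
Let $n\geqslant2$ and let $K$ be a Zariski dense subgroup of $\Gamma=\PSL_n(\bbZ)$. Then $\Gamma$ has a free maximal subgroup $H$ such that the action of $\Gamma$ on $\Gamma/H$ is faithful and $K$ is highly transitive on $\Gamma/H$.
\end{corollary}

\begin{remark}
We add some comments on these statements.
\begin{enumerate}[{\rm(I)}]
\item Rows~1 and~2 refer to the natural modules of $\mathrm{SO}_{2n+1}$ and $\Sp_{2n}$. We regard $B_2$ as $C_2$, and for $p=2$ we identify $B_n$ with $C_n$ through the bijective isogeny.
\item In each row $x$ has order $2$ or $3$ and $y$ is unipotent. So $\Gamma$ is highly transitive if $\bG$ has type $A$, $D$ or $E$, or if $\Gamma$ is torsion-free, or if $\Gamma$ has no nontrivial unipotent element. This covers all torsion-free lattices and all cocompact lattices in noncompact connected simple Lie groups with trivial centre. On the other hand, $\PSp_{2n}(\bbZ)$ with $n\geqslant2$ contains a pair from Row~2.
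\item The implication (a)$\Rightarrow$(c) is due to Hull and Osin~\cite{HO}. Mixed identities in the groups with two root lengths were found by Tomanov~\cite{Tom}; see also~\cite{Gor}. The pairs in Table~\ref{Tab} also occur in~\cite[Theorem~1.1]{GMT}, in connection with products of conjugacy classes. The new implication is (d)$\Rightarrow$(b).
\item The factor $H$ that we construct is not finitely generated, and we do not control $H\cap K$. Whether $\PSL_3(\bbZ)$ has an exact factorization into two free subgroups is left open.
\end{enumerate}
\end{remark}

We build $H$ by adjoining free generators in prescribed cosets, as Hull and Osin do in rank one. In higher rank the difficulty is that the new generators must be transverse to all translates of one another under the part of $H$ already built. We keep that part so sparse that a random choice succeeds. The ping-pong goes back to Tits~\cite{Tits}. Lemma~\ref{LemPing} is an elementary relative of the combination theorem for Anosov groups~\cite{DKL}, and Lemma~\ref{LemAvoid} is a finite form of Guivarc'h's regularity theorem for stationary measures~\cite{Gui}. Increasing unions of Anosov groups were used by Dey and Hurtado~\cite{DH} for another purpose. The classification of finite simple groups is not used.

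\section{Preliminaries}

This section reduces both theorems to a step that adjoins finitely many generators.

Let $\Gamma$ be an infinite group and $K\leqslant\Gamma$. Let $\calF$ be a family of subgroups of $\Gamma$ with $1\in\calF$. If $\Gamma$ is uncountable, assume that $\calF$ contains every union of a chain in $\calF$ that has cardinality less than $|\Gamma|$. For $l\geqslant1$ consider the following property.

\smallskip
\noindent$(\mathrm{E}_l)$\quad \emph{Let $H\in\calF$ and let $E\subseteq\Gamma\setminus H$ with $|E|<|\Gamma|$. Let $g_1,\dots,g_l,g_1',\dots,g_l'\in\Gamma$ be such that the cosets $g_iH$ are distinct and the cosets $g_i'H$ are distinct. Then there is $\gamma\in K$ such that, with $x_i=g_i'^{-1}\gamma g_i$, the group $\langle H,x_1,\dots,x_l\rangle$ is the free product of $H$ and a free group with basis $x_1,\dots,x_l$, lies in $\calF$, and is disjoint from $E$.}
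\smallskip

\begin{lemma}\label{LemRec}
If $(\mathrm{E}_1)$ holds, then $\Gamma=HK$ for a core-free free subgroup $H$. If $(\mathrm{E}_l)$ holds for all $l$, then $H$ can be chosen so that $K$ is highly transitive on $\Gamma/H$.
\end{lemma}

\begin{proof}
List, in a sequence of length $|\Gamma|$, all nontrivial elements of $\Gamma$ and all pairs of $l$-tuples from $\Gamma$. Take only $l=1$ for the first assertion and all $l$ for the second. We define increasing subgroups $H_\nu\in\calF$ and increasing sets $E_\nu\subseteq\Gamma\setminus H_\nu$. We start from $1$ and $\emptyset$, and take unions at limit ordinals.

Suppose that the $\nu$th term is an element $g$. If $g\notin H_\nu$, add $g$ to $E_\nu$. If $g\in H_\nu$, then $(\mathrm{E}_1)$ gives $x$ with $\langle H_\nu,x\rangle=H_\nu*\langle x\rangle$, and we add $x^{-1}gx\notin H_\nu$ to $E_\nu$. In both cases $H_\nu$ is unchanged. Suppose that the $\nu$th term is a pair of tuples. If they satisfy the coset condition for $H_\nu$, let $H_{\nu+1}$ be the group provided by $(\mathrm{E}_l)$; otherwise do nothing.

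The union $H$ of the $H_\nu$ is free. It misses a conjugate of each $g\neq1$, so it is core-free, and hence of infinite index. Two tuples that satisfy the coset condition for $H$ satisfied it when they were treated. So some $\gamma\in K$ has $\gamma g_iH=g_i'H$ for all $i$.
\end{proof}

\section{Notation}\label{SecNot}

Let $\Omega$ be the ground field. We may replace $\Omega$ by any algebraically closed field over which the given subgroups are realized. Fix a Borel subgroup $B$ and a maximal torus $T\leqslant B$. Let $\Delta$ be the set of simple roots, $\omega_\alpha$ the fundamental weights, $U_\alpha=\{u_\alpha(t)\}$ the root subgroups, and $w_0$ the longest element of the Weyl group. Write $\iota=-w_0$, and let $x=x_sx_u$ be the Jordan decomposition.

For a dominant weight $\lambda\neq0$, let $\supp\,\lambda$ be the set of $\alpha\in\Delta$ such that $\omega_\alpha$ occurs in $\lambda$. Let $V=L(\lambda)$ be the irreducible module of highest weight $\lambda$, and put $d=\dim V$. Elements of $\bG$ act on $V$ by matrices that are defined up to scalars. We use the same symbol for an element and for one of its matrices. Vectors are columns and linear functionals are rows, so $u\psi$ is a matrix of rank one and $\psi u$ is a scalar.

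Let $v_0$ be a highest weight vector, and let $\varphi_0$ be the coordinate of a lowest weight vector. A \emph{flag} is a pair $g(v_0,\varphi_0)=(gv_0,\varphi_0g^{-1})$ with $g\in\bG$, each entry being taken up to scalars. A matrix $m$ is \emph{degenerate} if $\varphi mv=0$ for every flag $(v,\varphi)$. The degenerate matrices form a subspace that is invariant under conjugation by $\bG$ and contains the identity. This subspace contains no matrix $u\psi$ of rank one. Indeed, $\varphi_0g^{-1}u\neq0$ and $\psi gv_0\neq0$ are nonempty open conditions on $g$.

The next notation is used in both proofs of $(\mathrm{E}_l)$. Let $H$, $g_i$, $g_i'$ be as in $(\mathrm{E}_l)$. Call the $2l$ symbols $x_i^{\pm1}$ \emph{letters}. A \emph{reduced word} is an expression
\begin{equation}\label{EqWord}
h_0y_1h_1\cdots y_mh_m
\end{equation}
with letters $y_j$ and $h_j\in H$, where $h_j\neq1$ whenever $y_{j+1}=y_j^{-1}$. A triple $(x,h,y)$, with letters $x,y$ and $h\in H$, is \emph{proper} if $x\neq y$ or $h\neq1$. Thus the triples $(y_j^{-1},h_j,y_{j+1})$ in~\eqref{EqWord} are proper.

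Given flags $\xi_+=(v_+,\varphi_-)$ and $\xi_-=(v_-,\varphi_+)$ and elements $a,b\in\bG$, attach a flag to each letter by
\begin{equation}\label{EqFlags}
(v_x,\varphi_x)=
\begin{cases}
g_i'^{-1}a\,\xi_+&\text{if }x=x_i,\\
g_i^{-1}b\,\xi_-&\text{if }x=x_i^{-1}.
\end{cases}
\end{equation}
Suppose that $\tau$ and $\tau^{-1}$ tend, up to scalars, to $v_+\varphi_+$ and $v_-\varphi_-$, and put $\gamma=a\tau b^{-1}$ and $x_i=g_i'^{-1}\gamma g_i$. Then each letter $x$ tends, up to scalars, to $v_x\varphi_{x^{-1}}$.

We say that a flag $(v,\varphi)$ \emph{avoids} a set $\calM$ of matrices if $\varphi mv\neq0$ for all $m\in\calM$.

\begin{lemma}\label{LemFinite}
Suppose that no nontrivial element of $H$ is degenerate. If $l>1$, suppose the same of $\Gamma$. Let $F\subseteq H$ be finite. Then there are finite sets $\calM_+$ and $\calM_-(a)$, for $a\in\bG$, of nondegenerate matrices with the following property. If $a\xi_+$ avoids $\calM_+$ and $b\xi_-$ avoids $\calM_-(a)$, then $\varphi_xhv_y\neq0$ for all proper triples $(x,h,y)$ with $h\in F$.
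\end{lemma}

\begin{proof}
If $x=x_i$ and $y=x_j$, the condition says that $a\xi_+$ avoids $g_i'hg_j'^{-1}$. This element is nontrivial by the coset condition, and it is conjugate to $h$ if $l=1$. So it is nondegenerate. The case $x=x_i^{-1}$, $y=x_j^{-1}$ is the same, with $b\xi_-$ and $g_ihg_j^{-1}$. In the other cases, for fixed $a$, the condition on $b\xi_-=(v,\varphi)$ has the form $\psi v\neq0$ or $\varphi u\neq0$, with $\psi$ or $u$ nonzero. It holds if $b\xi_-$ avoids a suitable matrix $u\psi$ of rank one.
\end{proof}

\section{Adjoining generators in countable groups}

In this section $K\leqslant\Gamma$ are countable dense subgroups of $\bG$.

\begin{lemma}\label{LemAbs}
If $K$ is not locally finite, then we may take $\Omega$ to be complete for an absolute value such that, for some $\gamma\in K$, not all eigenvalues of $\mathrm{Ad}\,\gamma$ have absolute value $1$.
\end{lemma}

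\begin{proof}
By Schur's theorem $K$ has an element of infinite order. Take a finitely generated $K_0\leqslant K$ whose closure has the largest possible dimension. The identity component of this closure is nontrivial and is normalized by $K$, so $K_0$ is dense. The eigenvalues of $\mathrm{Ad}\,K_0$ have bounded degree over a finitely generated field. If they were all roots of unity, there would be finitely many of them. Then the characteristic polynomial of $\mathrm{Ad}\,g$ would be constant on $\bG$, which is false.

So some eigenvalue $z$ is not a root of unity. The field generated by $z$ has an absolute value with $|z|\neq1$; if $z$ is an algebraic number, this is Kronecker's theorem. Extend it to a countable algebraically closed field over which $\Gamma$ is realized, and complete.
\end{proof}

For the rest of the section $\Omega$ is algebraically closed and complete for a nontrivial absolute value. We use the maximum norms on $V$ and $\bigwedge^2V$ given by a basis of $V$, and operator norms for functionals and matrices. For $m\neq0$ put
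\[
\delta(m)=\|{\textstyle\bigwedge^2}m\|/\|m\|^2.
\]
Then $\delta(1)=1$. There is $C_0\geqslant1$, depending only on $d$, with the following two properties.
\begin{itemize}
\item Each $m\neq0$ has a rank one approximation $\pi(m)$ with $\|m-\pi(m)\|\leqslant C_0\delta(m)\|m\|$. (Use Gaussian elimination at a largest entry.)
\item If $m$ is within $\eta\leqslant1$ of a rank one matrix of norm $1$, then $\|\bigwedge^2m\|\leqslant C_0\eta$.
\end{itemize}

A matrix is \emph{proximal} if its eigenvalue of largest absolute value is unique and simple. Its powers then tend, up to scalars, to a projection of rank one. An element is \emph{biproximal} if both it and its inverse are proximal.

For $\gamma\in\bG$, conjugate $\gamma_s$ to $t\in T$ with $|\alpha(t)|\geqslant1$ for all $\alpha\in\Delta$. Let $\mu_\gamma$ be the linear function on weights with $\mu_\gamma(\alpha)=\log|\alpha(t)|$. In $L(\omega_\alpha)$ the weight $\omega_\alpha-\alpha$ occurs, and all weights other than $\omega_\alpha$ lie below it. Hence
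\begin{equation}\label{EqProx}
\gamma\text{ is proximal on }L(\omega_\alpha)\quad\text{if and only if}\quad\mu_\gamma(\alpha)>0.
\end{equation}

The existence of biproximal elements in the next lemma is essentially due to Tits~\cite{Tits}.

\begin{lemma}\label{LemProx}
\begin{enumerate}[{\rm(a)}]
\item There are a finite set $\Sigma\subseteq K$, with fixed matrices, and $c>0$ such that, for any unit vectors $u,u'$ and unit functionals $\psi,\psi'$, some $a\in\Sigma$ satisfies $|\psi au|\geqslant c$ and $|\psi'a^{-1}u'|\geqslant c$.
\item If $\inf_{g\in K}\delta(g)=0$, then $K$ contains a biproximal element.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Burnside's theorem, the elements of any dense subset of $\bG$ span $\End V$. So we can choose $2d^2-1$ elements of $K$, one at a time, such that any $d^2$ of them form a basis of $\End V$ and the same holds for their inverses. For small $c$, each of the two inequalities then fails for at most $d^2-1$ of these elements.

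(b) Take $g\in K$ with $\|g\|=1$ and $\delta=\delta(g)$ small. Write $\pi(g)=u\psi$ with $\|u\|=1$, and let $A$ be a multiple of $g^{-1}$ of norm $1$. All bounds below are independent of $g$. Applying~(a) to a vector $Az$ with $\|z\|=1$ and $\|Az\|\geqslant1/2$, we find $a\in\Sigma$ such that both functionals $\psi_\pm=\psi a^{\pm1}A$ are bounded away from $0$. For $y=gag^{-1}$, the elements $y^{\pm1}$ have matrices $u\psi_\pm+O(\delta)$. By~(a) again, there is $b\in\Sigma$ with $\psi_+bu$ and $\psi_-b^{-1}u$ bounded away from $0$.

So $yb$ and $(yb)^{-1}$ have bounded matrices whose traces are bounded away from $0$ and whose exterior squares are $O(\delta)$. For such a matrix the largest eigenvalue is bounded away from $0$, and the product of the two largest is $O(\delta)$. Hence $yb$ is biproximal when $\delta$ is small.
\end{proof}

Let $W\subseteq\End V$ be the span of the matrices $v\varphi$, where $(v,\varphi)$ is a flag. A matrix $m$ defines the functional $P_m\colon w\mapsto\tr(mw)$ on $W$, and $P_m(v\varphi)=\varphi mv$. By Lemma~\ref{LemProx}(a) there is $c_1>0$ such that
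\begin{equation}\label{EqRankOne}
\|P_{u\psi}\|\geqslant c_1\|u\|\|\psi\|\quad\text{for all }u\text{ and }\psi.
\end{equation}
Consequently there is $\delta_0>0$ such that every $m$ with $\delta(m)<\delta_0$ is nondegenerate.

From now on assume that $K$ contains an element that is proximal on $V$. By Lemma~\ref{LemProx}(b) we may fix a biproximal $\gamma_0\in K$. Let $v_\pm\varphi_\pm$ be the limit, up to scalars, of $\gamma_0^{\pm N}$ as $N\to\infty$. Conjugating $(\gamma_0)_s$ into $T$ as above shows that $\xi_+=(v_+,\varphi_-)$ is a flag. Likewise $\xi_-=(v_-,\varphi_+)$ is a flag.

\begin{lemma}\label{LemAvoid}
There are $\sigma,\varepsilon>0$ with the following property. Let $\xi\in\{\xi_+,\xi_-\}$, and let $\calM$ be a finite set of nondegenerate matrices. Let $(u_j,\psi_j,r_j)$ be finitely many triples consisting of a nonzero vector, a nonzero functional and a positive number, with $\sum_jr_j^\sigma<\varepsilon$. Then there is $a\in K$ such that $a\xi=(v,\varphi)$ avoids $\calM$ and, for all $j$,
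\[
|\varphi u_j|\geqslant r_j\|\varphi\|\|u_j\|\quad\text{and}\quad|\psi_jv|\geqslant r_j\|\psi_j\|\|v\|.
\]
\end{lemma}

\begin{proof}
We treat $\xi_+$. The same argument applies to $\xi_-$ and $\gamma_0^{-1}$, and we then take the smaller constants, with $\varepsilon\leqslant1$.

Let $\bG$ act on $W$ by conjugation, and put $e=v_+\varphi_-$. Then $\gamma_0$ is proximal on $W$. Its powers tend, up to scalars, to $w\mapsto\ell(w)e$ for a functional $\ell$ with $\ell(e)=1$. As $K$ is dense, there are $k_1=1,k_2,\dots,k_J\in K$, with $J\geqslant2$, such that the vectors $e_j=k_je$ span $W$ and $\ell(e_j)\neq0$. There is $c>0$ such that every functional $P$ on $W$ has a \emph{good} index $j$, meaning that $|P(e_j)|\geqslant2c\|P\|\|e_j\|$.

Let $O_j$ be the set of nonzero multiples of the points of a small ball about $e_j$. We take the balls so small that $\ell$ is bounded away from $0$ on them, and that $|P(w)|\geqslant c\|P\|\|w\|$ whenever $j$ is good for $P$ and $w\in O_j$. For large $N$, the element $f_j=k_j\gamma_0^N$ maps every $O_i$ into $O_j$. Fix such an $N$, and fix $M>1$ with $\|f_j\|\|f_j^{-1}\|\leqslant M$ on $W$ for all $j$.

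Let $a=f_{j_1}\cdots f_{j_n}$ with independent uniform indices, and let $P\neq0$. For $0\leqslant t<n$ put $q=f_{j_1}\cdots f_{j_t}$ and $w=q^{-1}ae$, so that $w\in O_{j_{t+1}}$. Given $q$, the index $j_{t+1}$ is good for $P\circ q$ with probability at least $1/J$. In that event
\[
|P(ae)|\geqslant c\|P\circ q\|\|w\|\geqslant cM^{-t}\|P\|\|ae\|.
\]
So this lower bound for $|P(ae)|$ fails with probability at most $(1-1/J)^{t+1}$, since it holds as soon as one of the first $t+1$ indices is good. Define $\sigma$ by $M^{-\sigma}=1-1/J$. For each $r>0$ and all large $n$ we obtain
\[
\mathrm{Prob}\big(|P(ae)|<r\|P\|\|ae\|\big)\leqslant(r/c)^\sigma.
\]

Apply this to $P_{u_j\psi_j}$ with $r=r_j/c_1$, and to $P_m$ for $m\in\calM$ with $r$ very small. If $\varepsilon\leqslant(cc_1)^\sigma$, the sum of the probabilities is less than $1$. So by~\eqref{EqRankOne} there is $a$ such that $a\xi_+=(v,\varphi)$ avoids $\calM$ and
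\[
|\varphi u_j|\,|\psi_jv|\geqslant r_j\|u_j\|\|\psi_j\|\|v\|\|\varphi\|\quad\text{for all }j.
\]
This implies both of the required inequalities.
\end{proof}

Fix $\sigma$ and $\varepsilon$. Call $H\leqslant\Gamma$ \emph{sparse} if it is free on a finite basis, with word length $|\cdot|$, and the following hold:
\begin{enumerate}[{\rm(S1)}]
\item there is $c_H>0$ such that $\|hh'\|\geqslant c_H\|h\|\|h'\|$ whenever $|hh'|=|h|+|h'|$;
\item $\sum_{h\in H}\delta(h)^\sigma<\infty$;
\item no nontrivial element of $H$ is degenerate.
\end{enumerate}
The trivial group is sparse. In the next two lemmas $H$, $g_i$, $g_i'$ are as in $(\mathrm{E}_l)$, and the vectors and functionals in~\eqref{EqFlags} are scaled to have norm~$1$.

\begin{lemma}\label{LemTrans}
Let $H$ be sparse. If $l>1$, suppose that no nontrivial element of $\Gamma$ is degenerate. Then there are $a,b\in K$ and $0<\rho\leqslant1$ such that
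\begin{equation}\label{EqTrans}
|\varphi_xhv_y|\geqslant\rho\|h\|\quad\text{for all proper triples }(x,h,y).
\end{equation}
\end{lemma}

\begin{proof}
If $H=1$, this follows from Lemmas~\ref{LemFinite} and~\ref{LemAvoid}. So let $H\neq1$. Put $C=C_0/c_H$, and let $\kappa$ be the largest of the numbers $\|g\|\|g^{-1}\|$ for $g\in\{g_i,g_i':1\leqslant i\leqslant l\}$. Let $S_n$ be the set of elements of length $n$ in $H$. By~(S2) we can fix $n$ such that
\[
l\sum_{q\in S_n}(4C\kappa\,\delta(q))^\sigma<\varepsilon\quad\text{and}\quad C\delta(q)\leqslant\tfrac12\ \text{ for all }q\in S_n.
\]
Write $\pi(q)$ as a multiple of $u_q\psi_q$ with $\|u_q\|=\|\psi_q\|=1$. Put $\beta=C\min_{q\in S_n}\delta(q)>0$. Let $F$ be the set of $h\in H$ with $|h|<n$ or $C_0\delta(h)>\beta^2/16$. It is finite by~(S2).

Choose $a$ by Lemma~\ref{LemAvoid}, using the set $\calM_+$ of Lemma~\ref{LemFinite} and the triples $(g_i'u_q,\psi_qg_i'^{-1},4C\kappa\delta(q))$ for $q\in S_n$ and $1\leqslant i\leqslant l$. Then choose $b$ in the same way, using $\calM_-(a)$ and the elements $g_i$. For every letter $x$ and every $q\in S_n$ we get
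\begin{equation}\label{EqFar}
|\varphi_xu_q|\geqslant4C\delta(q)\quad\text{and}\quad|\psi_qv_x|\geqslant4C\delta(q).
\end{equation}
Moreover $\varphi_xhv_y\neq0$ for the finitely many proper triples with $h\in F$.

Now let $h\notin F$, and let $q\in S_n$ be the initial segment of $h$. By~(S1) we have $h=u_q\psi+R$ for some $\psi$, with $\|R\|\leqslant C\delta(q)\|h\|$. Then $\|\psi\|\geqslant\|h\|/2$, and~\eqref{EqFar} gives $\|\varphi_xh\|\geqslant C\delta(q)\|h\|\geqslant\beta\|h\|$. Using the final segment of $h$ we get $\|hv_y\|\geqslant\beta\|h\|$ in the same way. The matrix $\pi=\pi(h)$ has rank one and is within $\beta^2\|h\|/16$ of $h$. Therefore
\[
|\varphi_x\pi v_y|=\frac{\|\varphi_x\pi\|\,\|\pi v_y\|}{\|\pi\|}\geqslant\frac{\beta^2}{8}\|h\|,
\]
and so $|\varphi_xhv_y|\geqslant\beta^2\|h\|/16$.
\end{proof}

\begin{lemma}\label{LemPing}
Let $H$ be sparse, let $E\subseteq\Gamma\setminus H$ be finite, and assume~\eqref{EqTrans}. Then there is $\eta>0$ with the following property. If $x_1,\dots,x_l\in\Gamma$, and each letter $x$ has a matrix with $\|x-v_x\varphi_{x^{-1}}\|\leqslant\eta$, then $H'=\langle H,x_1,\dots,x_l\rangle$ is the free product of $H$ and a free group with basis $x_1,\dots,x_l$. Moreover $H'$ is sparse and disjoint from $E$.
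\end{lemma}

\begin{proof}
Assume $\eta\leqslant\rho^2/16$. As there are at least two letters, \eqref{EqTrans} gives $\|\varphi_xh\|\geqslant\rho\|h\|$ and $\|hv_x\|\geqslant\rho\|h\|$ for all $x$ and $h$.

We claim that a reduced word $w$ beginning with a letter $y$ satisfies
\begin{equation}\label{EqLeft}
\|w-v_y\psi\|\leqslant\tfrac18\rho\|w\|\quad\text{for some }\psi.
\end{equation}
Suppose first that $w'$ is empty, or that $w'$ begins with a letter $z$, satisfies~\eqref{EqLeft}, and $(x,h,z)$ is proper. Then
\begin{equation}\label{EqStep}
\|\varphi_xhw'\|\geqslant\big(\tfrac78\rho-\tfrac18\rho\big)\|h\|\|w'\|=\tfrac34\rho\|h\|\|w'\|.
\end{equation}
Now write $w=yhw'$, with $w'$ empty or beginning with a letter, and use induction on the number of letters. We have $w=v_y(\varphi_{y^{-1}}hw')+R$ with $\|R\|\leqslant\eta\|h\|\|w'\|$. By~\eqref{EqStep},
\begin{equation}\label{EqGrow}
\|w\|\geqslant\tfrac12\rho\|h\|\|w'\|.
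\end{equation}
So $\|R\|\leqslant2\eta\|w\|/\rho\leqslant\rho\|w\|/8$, which proves the claim. By symmetry, a reduced word $w$ ending with a letter $y$ is within $\rho\|w\|/8$ of $u\varphi_{y^{-1}}$ for some $u$.

Let $w_1hw_2$ be reduced, where $w_1$ is empty or ends with a letter, and $w_2$ is empty or begins with a letter. Then
\begin{equation}\label{EqJunction}
\|w_1hw_2\|\geqslant\tfrac12\rho\|w_1\|\|h\|\|w_2\|.
\end{equation}
For empty $w_1$ this follows from~\eqref{EqStep}. Otherwise it follows from~\eqref{EqStep} and the approximation of $w_1$, since $\frac78\cdot\frac34-\frac18>\frac12$.

For the word $w$ in~\eqref{EqWord} with $m\geqslant1$, the inequalities~\eqref{EqGrow} and~\eqref{EqJunction} give $\|w\|\geqslant(\rho/2)^{m+1}\prod_j\|h_j\|$. Also $\|\bigwedge^2y\|\leqslant C_0\eta$ for each letter $y$. Putting $\zeta=16C_0\eta/\rho^4$, we obtain
\[
\delta(w)\leqslant\zeta^m\prod_{j=0}^m\delta(h_j).
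\]
Let $Z=\sum_{h\in H}\delta(h)^\sigma$, and choose $\eta$ so small that $2l\zeta^\sigma Z<1$. Then the sum of $\delta(w)^\sigma$ over all reduced words with $m\geqslant1$ is at most $Z\sum_{m\geqslant1}(2l\zeta^\sigma Z)^m$. This tends to $0$ with $\eta$. So for small $\eta$, every such $w$ has $\delta(w)$ smaller than $1$, than $\delta_0$, and than $\delta(g)$ for all $g\in E$. Thus $w$ is nontrivial, nondegenerate and outside $E$. Hence $H'$ is the stated free product, misses $E$, and satisfies (S2) and~(S3).

Finally, a product without cancellation in $H'$ has the form $(w_1h')(h''w_2)$, with $w_1,w_2$ as in~\eqref{EqJunction} and $|h'h''|=|h'|+|h''|$. So~(S1) holds for $H'$ with the constant $\rho c_H/2$.
\end{proof}

\begin{proposition}\label{PropCount}
Let $K\leqslant\Gamma$ be countable dense subgroups of $\bG$ such that $K$ has an element that is proximal on $V$. Then the family of sparse subgroups satisfies $(\mathrm{E}_1)$. If no nontrivial element of $\Gamma$ is degenerate on $V$, then it satisfies $(\mathrm{E}_l)$ for all $l$.
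\end{proposition}

\begin{proof}
Take $a,b,\rho$ from Lemma~\ref{LemTrans}, and put $\gamma=a\gamma_0^Nb^{-1}\in K$. As $N\to\infty$, each letter $x$ tends, up to scalars, to $v_x\varphi_{x^{-1}}$. So Lemma~\ref{LemPing} applies for large $N$.
\end{proof}

\section{Adjoining generators in uncountable groups}

For uncountable groups, transcendence takes the place of the estimates above. Let $\Bbbk$ be an algebraically closed subfield of $\Omega$. A point of an irreducible variety defined over $\Bbbk$ is \emph{generic over $\Bbbk$} if it lies in no proper closed subset defined over $\Bbbk$.

\begin{lemma}\label{LemGeneric}
If $K$ is a dense subgroup of $\bG$ and $|\Bbbk|<|K|$, then $K$ contains a point of $\bG$ that is generic over $\Bbbk$.
\end{lemma}

\begin{proof}
Let $Y\subseteq\bG$ be an irreducible closed set of least dimension with $|K\cap Y|>|\Bbbk|$. Then $\dim Y>0$, and each proper closed subset of $Y$ contains at most $|\Bbbk|$ elements of $K$. So $K$ contains a generic point of $Y$ over any algebraically closed field of definition of $Y$ of cardinality $|\Bbbk|$.

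Among the closures of the products $k_1Yk_2Y\cdots k_mY$ with $k_i\in K$, let $X$ have the largest dimension. Let $k\in K$ and $y,y'\in Y$. By maximality, both $Xky$ and $Xky'$ equal the closure of $XkY$. So the right stabilizer of $X$ contains $kyy'^{-1}k^{-1}$. This stabilizer is closed and $K$ is dense, so it contains a nontrivial normal subgroup of $\bG$. Hence $X=\bG$.

Enlarge $\Bbbk$, keeping its cardinality, so that $Y$ and the $k_i$ are defined over it. Choose $y_1,\dots,y_m\in K\cap Y$, each generic in $Y$ over the algebraically closed field generated by $\Bbbk$ and its predecessors. Then $k_1y_1\cdots k_my_m$ is generic in $\bG$ over $\Bbbk$.
\end{proof}

\begin{proposition}\label{PropUncount}
Let $K\leqslant\Gamma$ be dense subgroups of $\bG$ with $|K|=|\Gamma|$ uncountable. Let $\calF$ consist of the subgroups of $\Gamma$ of cardinality less than $|\Gamma|$ in which no nontrivial element is degenerate on $V$. Then $\calF$ satisfies $(\mathrm{E}_1)$. If no nontrivial element of $\Gamma$ is degenerate on $V$, then it satisfies $(\mathrm{E}_l)$ for all $l$.
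\end{proposition}

\begin{proof}
Take $\Bbbk$ with $|\Bbbk|<|\Gamma|$ over which $H$, $E$, $g_i$, $g_i'$ are realized. By Lemma~\ref{LemGeneric} there is $\gamma\in K$ that is generic over $\Bbbk$. A reduced word~\eqref{EqWord} with $m\geqslant1$ defines a morphism $g\mapsto w(g)$ of $\bG$ over $\Bbbk$, by the substitution $x_i=g_i'^{-1}gg_i$. It suffices to show that this morphism is nonconstant and takes some nondegenerate value. For then $w(\gamma)$ is nondegenerate and does not lie in $\bG(\Bbbk)$, so it lies outside $H\cup E$.

Let $\tau$ be a cocharacter of $T$ that pairs positively with all simple roots. Up to scalars, $\tau(t)^{\pm1}$ is a polynomial in $t^{-1}$ with constant term $v_\pm\varphi_\pm$ of rank one. Here $(v_+,\varphi_-)=(v_0,\varphi_0)$, and $(v_-,\varphi_+)$ is its translate by $w_0$. By Lemma~\ref{LemFinite} there are $a,b\in\bG$ such that $\varphi_{y_j^{-1}}h_jv_{y_{j+1}}\neq0$ for $1\leqslant j<m$.

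Then $w(a\tau(t)b^{-1})$ is, up to scalars, a polynomial in $t^{-1}$ whose constant term is a nonzero multiple of $h_0v_{y_1}\varphi_{y_m^{-1}}h_m$. This matrix has rank one. So the polynomial does not stay in the subspace of degenerate matrices, nor on the line spanned by an invertible matrix.
\end{proof}

\section{Degenerate elements and the pairs in Table~\ref{Tab}}

We now look for a module on which no nontrivial element of $\Gamma$ is degenerate. For $x\in\bG$, let $w_x$ be the element $w$ of the Weyl group such that $g^{-1}xg\in BwB$ for all $g$ in a dense open set. Every other Bruhat cell that meets the class of $x$ lies in the closure of this one, and so has smaller length. Put
\[
J(x)=\{\alpha\in\Delta:w_x\alpha>0\}.
\]
The description of $w_x$ in the next lemma is known~\cite{CLT}; we include a proof that works for all $p$.

\begin{lemma}\label{LemCell}
Let $J=J(x)$, and let $w_J$ be the longest element of the corresponding parabolic subgroup of the Weyl group. Then $w_x$ fixes each root in $J$, and $w_x=w_0w_J$. The element $x$ is degenerate on $L(\lambda)$ if and only if $J\cap\supp\,\lambda\neq\emptyset$.
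\end{lemma}

\begin{proof}
Write $w=w_x$, and let dots denote representatives in $N_\bG(T)$. After conjugation, $x=b\dot w$ with $b\in B$. Suppose that $\alpha\in J$ and $w\alpha\neq\alpha$, and let $s=s_\alpha$. Then $\ell(ws)>\ell(w)$, and $U_{w\alpha}$ lies in the unipotent radical of the minimal parabolic subgroup for $\alpha$. Conjugating $x$ by $u_\alpha(t)\dot s$ therefore gives an element of $B\dot s^{-1}u_\alpha(t')\dot w\dot s$, where $t'$ takes all values as $t$ varies. If $\ell(sws)>\ell(ws)$, this element lies in $BswsB$. Otherwise it lies in $BwsB$ when $t'\neq0$, because $\dot s^{-1}u_\alpha(t')\in BU_{-\alpha}$. Either way the class meets a longer cell, which is impossible.

So $w$ fixes $J$ pointwise. For $\alpha\in\Delta\setminus J$, the root $w\alpha$ is then negative and outside the span of $J$. It follows that $ww_J$ makes every simple root negative, that is, $w=w_0w_J$.

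Finally, for $x'\in Bw'B$ we have $\varphi_0x'v_0\neq0$ exactly when $w'\lambda=w_0\lambda$. This is an open condition on $x'$. So $x$ is nondegenerate if and only if $w_J\lambda=\lambda$.
\end{proof}

Let $\theta$ be the highest root. If there are two root lengths, let $\theta'$ be the highest short root; then $\supp\,\theta$ and $\supp\,\theta'$ are single nodes. We use the following facts on closures of unipotent classes in simple algebraic groups~\cite{Spa}.
\begin{enumerate}[{\rm(U1)}]
\item The closure of a nontrivial unipotent class contains the long root elements, with exceptions only in types $B_n$, $C_n$, $F_4$ for $p=2$ and $G_2$ for $p=3$. In $F_4$ and $G_2$ the only exception is the class of short root elements.
\item In types $C_n$, $F_4$ and $G_2$, the closure of a nontrivial unipotent class contains the short root elements, unless it is the class of long root elements.
\end{enumerate}

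\begin{lemma}\label{LemTable}
Let $1\neq z\in\bG$. If $z$ is degenerate on $L(\theta)$, then $\bG$ has two root lengths and $z$ is as in column $x$ of Table~$\ref{Tab}$. If $z$ is degenerate on $L(\theta')$, then $z$ is as in column $y$.
\end{lemma}

\begin{proof}
Let $z$ be degenerate on $L(\lambda)$, where $\lambda\in\{\theta,\theta'\}$. Then so is every element in the closure of its class. Let $\alpha$ be a root of the same length as $\lambda$. A vector of weight $\alpha$ and the coordinate of weight $-\alpha$ form a flag. A noncentral element of $T\langle U_\alpha,U_{-\alpha}\rangle$ has a conjugate in $U_\alpha\dot s_\alpha TU_\alpha$, which this flag avoids. So the closure of the class of $z$ contains no such element. It does contain $z_s$, which we take in $T$. Hence $\alpha(z_s)=1$ for all roots $\alpha$ of the length of $\lambda$.

Let $\lambda=\theta'$. The short roots span the root lattice, so $z$ is unipotent. The closure of its class contains no short root element. In types $C_n$, $F_4$ and $G_2$ we apply~(U2). In type $B_n$, degeneracy on the natural module means that $(zv,v)=0$ for all singular $v$. So $z+z^{-1}$ is a scalar, and $(z-1)^2=0$.

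Let $\lambda=\theta$. In type $C_n$, Lemma~\ref{LemCell} shows that $z$ is degenerate on the natural module, which is the condition in Row~2. Now exclude this type. If $z_s=1$, then~(U1) leads to Row~4 or Row~6. If $z_s\neq1$, then, as $z_s$ is killed by all long roots, it is the element $x$ of Row~1, 3 or~5. Its connected centralizer has type $D_n$, $B_4$ or $A_2$ respectively. If $z_u\neq1$, then~(U1) in this centralizer puts $z_su_\alpha(1)$ in the closure of the class of $z$ for a long root $\alpha$, which is impossible. So $z=z_s$.
\end{proof}

\begin{lemma}\label{LemIdentity}
A subgroup $\Gamma$ of $\bG$ that contains a pair $(x,y)$ of nontrivial elements as in Table~$\ref{Tab}$ has a mixed identity.
\end{lemma}

\begin{proof}
We show that $\langle y,y^x\rangle$ is nilpotent of class at most $\dim\bG$ for every such pair. This is enough. Indeed, $y$ may be replaced by any conjugate, while $\langle y^t,y^{tx}\rangle\leqslant\Gamma*\langle t\rangle$ is a free product of two nontrivial groups and so is not nilpotent. Thus some iterated commutator in $y^t$ and $y^{tx}$ is a mixed identity.

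In Row~1, write $-x=1-2P$, where $P$ is the orthogonal projection onto a nonsingular line, and write $y=1+N$. As $N^2=0$, the matrix $N$ is skew, so $PNP=0$. Hence $N^x=N-2(PN+NP)$ and $NN^x=-2NPN=N^xN$. So $y$ and $y^x$ commute.

In the other rows we claim that $x$ is degenerate on $L(\theta)$. In Row~2 this follows from Lemma~\ref{LemCell}. In Rows~3--6 the class of $x$ has dimension $16$ for $F_4$ and $6$ for $G_2$, and $x$ is nondegenerate on $L(\theta')$ by Lemma~\ref{LemTable}. Suppose that $x$ is also nondegenerate on $L(\theta)$. Then $\ell(w_x)\geqslant20$ for $F_4$, and $w_x=w_0$ for $G_2$. Take $x\in Bw_xB$. Then $C_B(x)\leqslant B\cap xBx^{-1}$, and the latter group has codimension $\ell(w_x)$ in $B$. For $F_4$ this is a contradiction. For $G_2$ it forces $x$ to centralize the maximal torus $B\cap xBx^{-1}$, so $x\in B$, again a contradiction. The claim follows.

We may now take $y\in U_\theta$, and then $x^{-1}\in BwB$ for some $w$. By the claim, $w^{-1}\theta\neq-\theta$, that is, $w\theta\neq-\theta$. As $B$ normalizes $U_\theta$, the pair $(U_\theta,U_\theta^x)$ is conjugate to $(U_\theta,U_{w\theta})$. These two root subgroups lie in a common maximal unipotent subgroup.
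\end{proof}

For countable $\Gamma$ we need a module that has a proximal element as well as no degenerate one. The next lemma shows that the two requirements are compatible.

\begin{lemma}\label{LemNode}
Let $\Omega$ be complete for an absolute value, and let $\Gamma$ be a countable dense subgroup of $\bG$ such that
\[
\Theta=\{\alpha\in\Delta:\mu_\gamma(\alpha)>0\text{ for some }\gamma\in\Gamma\}
\]
is nonempty. Suppose that some $\beta\in\Delta$ lies outside $J(x)$ for all $1\neq x\in\Gamma$. Then some node of $\Theta$ has the same property.
\end{lemma}

\begin{proof}
Let $\alpha_0\in\Theta$ be as near as possible to $\beta$ in the Dynkin diagram. Suppose that $\alpha_0\in J=J(x)$ for some $1\neq x\in\Gamma$. Let $\alpha$ be the first node outside $J$ on the path from $\alpha_0$ to $\beta$. It is nearer to $\beta$ than $\alpha_0$ is, so $\alpha\notin\Theta$. It is adjacent to the component of $J$ containing $\alpha_0$. Since the root $w_J\alpha$ is dominant with respect to $J$, its support contains that whole component. So for $w=w_x=w_0w_J$, the positive root $-w\alpha$ involves $\iota\alpha_0$.

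As $\mu_{\gamma^{-1}}=\mu_\gamma\circ\iota$, there is $\gamma\in\Gamma$ such that $\mu=\mu_\gamma$ has $\mu(\iota\alpha_0)>0$. Choose $T$ and $B$ such that $\gamma_s\in T$ and $|\alpha'(\gamma_s)|\geqslant1$ for all $\alpha'\in\Delta$. By density we may replace $x$ by a $\Gamma$-conjugate of the form $b\dot wb'$ with $b,b'\in B$. Then
\[
\gamma_s^{-N}x\gamma_s^N=b_N\,\dot w\,t^N\,b_N',\qquad t=\dot w^{-1}\gamma_s^{-1}\dot w\gamma_s\in T,
\]
where $b_N$, $b_N'$ and their inverses are bounded. For $\alpha'\in\Delta$ we have $\log|\alpha'(t)|=\mu(\alpha')-\mu(w\alpha')$. This is $0$ for $\alpha'\in J$, is nonnegative for $\alpha'\notin J$, and is positive for $\alpha'=\alpha$. By~\eqref{EqProx}, $t$ is proximal on $L(\omega_\alpha)$, so $\delta(t^N)$ tends to $0$ exponentially there.

The powers $\gamma_u^{\pm N}$ grow at most polynomially. Hence $\delta(\gamma^{-N}x\gamma^N)\to0$ on $L(\omega_\alpha)$. By Lemma~\ref{LemProx}(b) and~\eqref{EqProx} we get $\alpha\in\Theta$, a contradiction.
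\end{proof}

\section{Proof of Theorems~\ref{ThmFactor} and~\ref{ThmHigh}}

\begin{proof}[Proof of Theorem~$\ref{ThmFactor}$]
If $\Gamma$ is uncountable, apply Proposition~\ref{PropUncount} with any $V$. If $\Gamma$ is countable, then by Lemma~\ref{LemAbs} and~\eqref{EqProx} some element of $K$ is proximal on some $L(\omega_\alpha)$, and Proposition~\ref{PropCount} applies. In both cases $(\mathrm{E}_1)$ holds, and Lemma~\ref{LemRec} gives $H$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{ThmHigh}$]
Clearly (b) implies~(a), and (c) implies~(d) by Lemma~\ref{LemIdentity}.

Assume~(a). By~\cite[Theorem~5.9]{HO}, a countable highly transitive group either contains the finitary alternating group of infinite degree as a normal subgroup or has no mixed identity. The first alternative is impossible in a linear group. Any finite subset of $\Gamma$ lies in a countable subgroup that acts faithfully and highly transitively on a countable set, as one sees by a countable closure process. So~(c) holds.

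Assume~(d). By Lemma~\ref{LemTable}, there is $\lambda\in\{\theta,\theta'\}$ such that no nontrivial element of $\Gamma$ is degenerate on $L(\lambda)$. By Lemma~\ref{LemCell}, a node $\beta\in\supp\,\lambda$ lies outside $J(x)$ for all $1\neq x\in\Gamma$.

If $\Gamma$ is uncountable, apply Proposition~\ref{PropUncount} with $K=\Gamma$ and $V=L(\lambda)$. If $\Gamma$ is countable, choose an absolute value by Lemma~\ref{LemAbs}. Then Lemmas~\ref{LemNode} and~\ref{LemCell} give $\alpha\in\Delta$ such that, on $L(\omega_\alpha)$, the group $\Gamma$ has a proximal element and no nontrivial degenerate element. Apply Proposition~\ref{PropCount} with $K=\Gamma$ and $V=L(\omega_\alpha)$. In both cases $(\mathrm{E}_l)$ holds for all $l$, and Lemma~\ref{LemRec} gives~(b).
\end{proof}

\begin{proof}[Proof of Corollary~$\ref{CorFree}$]
Let $\Gamma$ be dense and not locally finite. By Theorem~\ref{ThmFactor} it suffices to find a dense free subgroup $K\leqslant\Gamma$ with $|K|=|\Gamma|$. Tits~\cite[Theorems~3 and~4]{Tits} proved that $\Gamma$ has a dense free subgroup, which settles the countable case.

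If $\Gamma$ is uncountable, use Lemma~\ref{LemGeneric} to choose $|\Gamma|$ elements of $\Gamma$ in succession, each generic over the algebraically closed field generated by its predecessors. By the proof of Proposition~\ref{PropUncount}, they are a basis of a free group $K$. The closures of the subgroups generated by the initial segments increase strictly until they reach $\bG$, and until then their dimension goes up at each limit ordinal. So $K$ is dense.

Finally, let $\Gamma$ be a simple linear group that is not locally finite. Its Zariski closure is connected and nonsolvable, so it has an adjoint simple quotient $\bG$. The group $\Gamma$ embeds in $\bG$ as a dense subgroup.
\end{proof}

\begin{proof}[Proof of Corollary~$\ref{CorZ}$]
Take $\Omega=\mathbb{C}$ and let $V$ be the natural module. The flags are all pairs $(v,\varphi)$ with nonzero entries and $\varphi v=0$, so only scalar matrices are degenerate. By a theorem of Goldsheid and Margulis~\cite{GoM}, every Zariski dense subgroup of $\SL_n(\mathbb{R})$ has an element that is proximal on $V$. Proposition~\ref{PropCount} and Lemma~\ref{LemRec} now give a core-free free subgroup $H$ such that $K$ is highly transitive on $\Gamma/H$. In particular $\Gamma$ is primitive on $\Gamma/H$, so $H$ is maximal.
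\end{proof}

\end{document}
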